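\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Levi problem]{The Levi problem without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every pseudoconvex domain in a separable complex UMD space is the domain of existence of a holomorphic function. In particular the Levi problem has a positive solution in all subspaces and quotients of $L_p[0,1]$, $1<p<\infty$, including those which fail the approximation property. The same is true in every space whose dual is separable and embeds in $L_1$. The proof adapts an averaging argument of Cowell and Kalton to analytic discs.
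\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces below are complex, subspaces are closed, and a domain is a nonempty connected open set. An open subset $\Omega$ of a Banach space $X$ is {\it pseudoconvex} if $\Omega=X$ or $-\log\dist(\cdot,X\setminus\Omega)$ is plurisubharmonic on $\Omega$. It is a {\it domain of existence} if it carries a holomorphic function which cannot be continued analytically across any part of the boundary. Domains of existence are pseudoconvex, and the {\it Levi problem} asks for the converse.

In finite dimensions the problem was solved by Oka, Bremermann and Norguet. Gruman \cite{Gruman} solved it in separable Hilbert space, Gruman and Kiselman \cite{GK} in spaces with a basis, and Noverraz \cite{Noverraz} in separable spaces with the bounded approximation property (BAP). Josefson \cite{Josefson} found a counterexample in $c_0(\Gamma)$ with $\Gamma$ uncountable. Since Enflo's example \cite{Enflo} it has been a standing question what happens in separable spaces without (BAP); see \cite{Mujica} and \cite{Dineen} for background. The later theory of pseudoconvex domains in \cite{Lempert} and \cite{Patyi} also relies on bases. We know of no separable space without (BAP) for which the Levi problem has been decided.

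Our purpose is to decide it for a large class of spaces which is defined without reference to approximation. Recall that $X$ is a {\it UMD space} if and only if the Riesz projection is bounded on $L_2(\T;X)$. Such spaces are reflexive, the class is closed under subspaces and quotients, and it contains $L_p$ and the Schatten class $S_p$ for $1<p<\infty$; see \cite{HNVW}. Many of them fail the approximation property, since $\ell_p$ has a subspace failing it whenever $p\neq2$ (\cite{Davie}, \cite{Szankowski}).

Our main result (Theorem \ref{main} and Corollary \ref{classes}) is that {\it every pseudoconvex domain in a separable UMD space is a domain of existence.} The same conclusion holds if $X^*$ is separable and embeds in $L_1$, for instance if $X$ is a quotient of $c_0$. We deduce that in any UMD space the plurisubharmonic hull of a compact set is its polynomial hull (Corollary \ref{hulls}).

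The idea comes from the work of Cowell and Kalton \cite{CK} on asymptotic unconditionality. To dispense with an approximation hypothesis on $X$, they place $X$ in a space with a shrinking basis, by Zippin's theorem \cite{Zippin}. Mazur's theorem then gives convex combinations $T$ of the partial sum operators in which the errors made by the individual truncations average out, and for which $T(B_X)$ lies very close to $X$ (\cite{CK}, Lemma 4.3). Kalton later used approximations of this kind in the uniform classification of Banach spaces \cite{Kalton}.

Plurisubharmonic functions are tested on analytic discs, so we need more: $T$ has to send each bounded disc in a suitable finite-dimensional quotient of $X$ close to an {\it analytic} disc in $X$. In Section \ref{discs} we isolate a property of $X$ which makes this possible, and we verify it for the two classes above. In Section \ref{extension} we show that pseudoconvex domains extend from $X$ to any space $Y$ such that bounded discs lift from $Y/X$ to $Y$. In Section \ref{mainsection} the averaging argument is used to build such a $Y$, for which the inclusion $X\to Y$ is a pointwise limit of finite-rank operators. This reduces the problem to the theorem of Gruman, Kiselman and Noverraz.

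We do not settle the Levi problem for all separable spaces. In Section \ref{uap} we show that a counterexample with separable dual would disprove the uniform approximation property for $H^\infty$.

\section{Lifting analytic discs}\label{discs}

Let $\D$ be the open unit disc and $m$ normalized Lebesgue measure on the unit circle $\T$. We write $H^\infty(E)$ for the bounded holomorphic maps $\D\to E$, with the supremum norm. If $E$ is finite-dimensional we identify $H^p(E)$ with a subspace of $L_p(E)=L_p(\T;E)$, and $H^p_0(E)$ consists of the functions vanishing at the origin. All pairings are bilinear.

Let $N$ be a subspace of finite codimension in $X$. Suppose $M\subset N$ also has finite codimension and $E\subset X$ is finite-dimensional. We call $(M,E)$ a {\it $C$-lifting pair for $N$} if for every $f\in H^\infty(X/M)$ there is $g\in H^\infty(E)$ such that $\|g\|_\infty\le C\|f\|_\infty$ and $f,g$ have the same image in $X/N$. We say that $X$ has the {\it disc lifting property (DL)} if, for some $C$, every subspace of finite codimension has a $C$-lifting pair.

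If there is a finite-rank operator $T$ on $X$ with $\|T\|\le C$ and $(I-T)X\subset N$, one can take $M=\ker T$ and $g=Tf$. The gain in (DL) is that $g(\zeta)$ may depend on the whole of $f$ and not just on $f(\zeta)$.

We begin with a form of the duality used in Nehari's theorem.

\begin{Lem}\label{duality}
Let $M,N,E$ be as above and let $f\in H^\infty(X/M)$. Suppose that
\begin{equation}\label{dual}
\Big|\int\langle f,b\rangle\,dm\Big|\le C\big\|a+b|_E\big\|_{L_1(E^*)},\qquad a\in H_0^\infty(E^*),\ b\in L_\infty(N^\perp).
\end{equation}
Then some $g\in H^\infty(E)$ with $\|g\|_\infty\le C$ has the same image in $X/N$ as $f$.
\end{Lem}

\begin{proof}
By \eqref{dual} the functional $a+b|_E\mapsto\int\langle f,b\rangle\,dm$ is well defined and has norm at most $C$. A Hahn--Banach extension to $L_1(E^*)$ is given by some $g\in L_\infty(E)$. Taking $b=0$ shows that $g\in H^\infty(E)$. Taking $a=0$ shows that $f$ and $g$ agree on $N^\perp$.
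\end{proof}

The use of an outer function to pass from $L_1$ to $L_2$ in the next proof is a standard device; see \cite{Pisier} for related vector-valued factorization and lifting results.

\begin{Prop}\label{UMD}
Every UMD space has (DL).
\end{Prop}

\begin{proof}
Let $\beta$ be the norm of the Riesz projection on $L_2(\T;X)$. Given $N$, choose a finite-dimensional $E\subset X$ such that $\|x^*\|\le2\|x^*|_E\|$ for $x^*\in N^\perp$. We show that $(N,E)$ is a $2\beta$-lifting pair for $N$.

Let $R$ denote the projection onto the nonpositive frequencies. On $L_2(E^*)$ it is the adjoint of the Riesz projection of $L_2(E)$, so its norm there is at most $\beta$. Take $f\in H^\infty(X/N)$ with $\|f\|_\infty=1$, take $a,b$ as in \eqref{dual}, and put $w=a+b|_E$. For $\epsilon>0$ let $\psi$ be an outer function with $|\psi|^2=\|w(\cdot)\|+\epsilon$ on $\T$. Both $\psi$ and $1/\psi$ belong to $H^\infty$. Thus $R(a/\psi)=0$, and
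$$\|R(b/\psi)\|_{L_2(N^\perp)}\le2\|R(w/\psi)\|_{L_2(E^*)}\le2\beta\|\psi\|_2.$$
Since $\psi f$ is analytic,
$$\Big|\int\langle f,b\rangle\,dm\Big|=\Big|\int\langle\psi f,R(b/\psi)\rangle\,dm\Big|\le2\beta\|\psi\|_2^2=2\beta(\|w\|_1+\epsilon).$$
Now let $\epsilon\to0$ and apply Lemma \ref{duality}.
\end{proof}

A Banach space has the {\it uniform approximation property (UAP)} if there are a constant $\lambda$ and a function $r$ such that every subspace of dimension at most $k$ is fixed pointwise by an operator of norm at most $\lambda$ and rank at most $r(k)$. Jones \cite{Jones} proved that $H^1$ has (UAP); see also \cite{Muller}. Ultrapowers of a space with (UAP) have (BAP), and an ultrapower of an $L_1$-space is again an $L_1$-space as a Banach lattice \cite{Heinrich}.

\begin{Prop}\label{L1}
If $X^*$ is separable and isomorphic to a subspace of $L_1[0,1]$, then $X$ has (DL).
\end{Prop}

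\begin{proof}
Fix $N$ and put $F=N^\perp$. Choose increasing sequences $(E_j)$ and $(F_j)$ of finite-dimensional subspaces of $X$ and $X^*$, with dense unions, such that $E_1+N=X$ and $F\subset F_1$. Let $M_j\subset X$ be the annihilator of $F_j$. Suppose that no $(M_j,E_j)$ is a $3$-lifting pair for $N$. Since $H^\infty(X/M_j)$ annihilates $H_0^1(F_j)$, Lemma \ref{duality} gives $a_j\in H_0^\infty(E_j^*)$ and $b_j\in L_\infty(F)$ such that, with $w_j=a_j+b_j|_{E_j}$,
\begin{equation}\label{far}
\|w_j\|_{L_1(E_j^*)}\le1,\qquad \dist_{L_1(F_j)}(b_j,H_0^1(F_j))\ge3.
\end{equation}
Let $P:E_1^*\to F$ be a left inverse of the restriction map, and put $c_j=P(a_j|_{E_1})\in H_0^\infty(F)$. Replacing $a_j$ by $a_j-c_j|_{E_j}$ and $b_j$ by $b_j+c_j$ does not affect \eqref{far}. After this change $b_j=P(w_j|_{E_1})$, so $(b_j)$ is bounded in $L_1(F)$.

Let $\U$ be a free ultrafilter on $\mathbb N$. Write $L_1(\T)_\U=L_1(\mu)$ and let $H=(H_0^1)_\U\subset L_1(\mu)$. Then $H$ has (BAP). For a fixed finite-dimensional space $G$ we have $L_1(\T;G)_\U=L_1(\mu;G)$ isometrically, because the norm of $G$ is approximated by maxima of the moduli of finitely many functionals. In particular $(b_j)$ defines some $b\in L_1(\mu;F)$.

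For $x\in\bigcup E_j$, the modulus of $(\langle x,w_j\rangle)_\U$ is at most $\|x\|\omega$, where $\omega=(\|w_j(\cdot)\|)_\U$ has norm at most one. As $X^*$ is separable, there is a Bochner integrable $w\in L_1(\mu;X^*)$ with $\|w\|_1\le1$ and $\langle x,w\rangle=(\langle x,w_j\rangle)_\U$ for these $x$. Put $a=w-b$. Then $\langle x,a\rangle\in H$ for every $x\in X$. Each $x^{**}\in X^{**}$ is the weak$^*$ limit of a bounded sequence in $X$, so $\langle x^{**},a\rangle\in H$ by dominated convergence.

We claim that $a$ is in the closure of $H\otimes X^*$ in $L_1(\mu;X^*)$. Regard $X^*$, with an equivalent norm, as a subspace of $L_1[0,1]$. The support of $a$ is $\sigma$-finite, so Fubini's theorem identifies $a$ with some $\tilde a\in L_1([0,1];L_1(\mu))$. By the previous paragraph the integral of $\tilde a$ over any Borel set lies in $H$. Hence $\tilde a$ is almost everywhere $H$-valued. By (BAP) and dominated convergence it is a limit of functions
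$$t\mapsto\sum_{i=1}^n\chi_i(\tilde a(t))\varphi_i,\qquad \varphi_i\in H,\ \chi_i\in L_1(\mu)^*.$$
On the support of $a$ each $\chi_i$ is given by a bounded function, and $\chi_i\circ\tilde a$ is the element $\int\chi_ia\,d\mu$ of $X^*$. This proves the claim.

Consequently there are $\varphi_1,\ldots,\varphi_n\in H$ and $x_1^*,\ldots,x_n^*\in\bigcup F_j$ with $\|b+\sum_i\varphi_ix_i^*\|_1<2$. If $\varphi_i=(\varphi_{i,j})_\U$ with $\varphi_{i,j}\in H_0^1$, then
$$\lim_\U\Big\|b_j+\sum_{i=1}^n\varphi_{i,j}x_i^*\Big\|_1<2,$$
which contradicts \eqref{far}.
\end{proof}

\section{Extending pseudoconvex domains}\label{extension}

We use the following standard facts. A plurisubharmonic function composed with a holomorphic map on $\D$ is subharmonic, and an open set is pseudoconvex if and only if its intersections with all finite-dimensional subspaces are (\cite{Mujica}, Sections 34--37). In particular pseudoconvexity is preserved by inverse images under bounded operators. In finite dimensions pseudoconvexity is a local property of the boundary and passes to increasing unions, and $\{u<0\}$ is pseudoconvex whenever $u$ is plurisubharmonic on a pseudoconvex set (\cite{JP}, Chapter 2).

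By a {\it closed disc} in an open set $U$ we mean a map $f$, holomorphic near $\overline\D$, with $f(\overline\D)\subset U$. Poletsky's theorem \cite{Poletsky} says that if $U\subset\C^n$ is open and $\phi$ is upper semicontinuous on $U$, then
$$z\mapsto\inf\Big\{\int\phi\circ f\,dm:\ f\text{ a closed disc in }U,\ f(0)=z\Big\}$$
is plurisubharmonic (possibly identically $-\infty$ on some components).

Throughout this section $X$ is a subspace of a Banach space $Y$ and $\pi:Y\to Y/X$ is the quotient map. We say that {\it discs lift from $Y/X$} if every $f\in H^\infty(Y/X)$ equals $\pi h$ for some $h\in H^\infty(Y)$ with $\|h\|_\infty\le\|f\|_\infty$.

\begin{Lem}\label{mean}
Suppose discs lift from $Y/X$, and let $\Omega\ne X$ be a pseudoconvex domain in $X$. Put
$$d(y)=\dist(y,X\setminus\Omega),\qquad U=\{y\in Y:\ 8\|\pi y\|<d(y)\}.$$
Then every closed disc $f$ in $U$ satisfies
$$\int\log d(f)\,dm\le\log d(f(0))+\log2.$$
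\end{Lem}

\begin{proof}
For $0\le r\le1$ put $f_r(\zeta)=f(r\zeta)$. Let $w_r$ be the positive continuous function on $\overline\D$ such that $\log w_r$ is harmonic on $\D$ and $w_r=d(f_r)$ on $\T$. Define
$$\kappa(r)=\max_{\zeta\in\overline\D}\frac{w_r(\zeta)}{d(f_r(\zeta))}.$$
By the maximum principle $\kappa$ is continuous, and $\kappa(0)=1$. We show that $\kappa(r)\le4$ implies $\kappa(r)\le2$. It will follow that $\kappa(1)\le2$, and evaluation at $\zeta=0$ gives the lemma.

Assume $\kappa(r)\le4$. Choose $\psi$ holomorphic on $\D$ with $|\psi|=w_r$. The function $\|\pi f_r/\psi\|$ is subharmonic, and it extends continuously to $\overline\D$ with boundary values below $1/8$. Thus $\pi f_r/\psi=\pi h$ for some $h\in H^\infty(Y)$ with $\|h\|_\infty\le1/8$. The holomorphic map $g=f_r-\psi h$ takes its values in $X$, and
\begin{equation}\label{close}
|d(g)-d(f_r)|\le\|g-f_r\|\le w_r/8\qquad\text{on }\D.
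\end{equation}
Since $d(f_r)\ge w_r/4$, we have $d(g)>0$, that is, $g(\D)\subset\Omega$. Pseudoconvexity of $\Omega$ now shows that $\log w_r-\log d(g)$ is subharmonic. By \eqref{close} its upper limit at each point of $\T$ is at most $\log(8/7)$. Hence $d(g)\ge7w_r/8$ on $\D$, and a second use of \eqref{close} gives $d(f_r)\ge3w_r/4$. So $\kappa(r)\le4/3$.
\end{proof}

\begin{Prop}\label{extend}
Suppose discs lift from $Y/X$. Then every pseudoconvex domain $\Omega$ in $X$ has the form $\widetilde\Omega\cap X$, where $\widetilde\Omega$ is a pseudoconvex open subset of $Y$.
\end{Prop}

\begin{proof}
We may assume $\Omega\ne X$. Let $d$ and $U$ be as in Lemma \ref{mean}, and note that $U\cap X=\Omega$. For a finite-dimensional subspace $L$ of $Y$ and $y\in U\cap L$, let $v_L(y)$ be the infimum of $-\int\log d(f)\,dm$ over the closed discs $f$ in $U\cap L$ with $f(0)=y$. Put $v(y)=\inf_{L\ni y}v_L(y)$. Lemma \ref{mean} and the constant discs give
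\begin{equation}\label{sandwich}
-\log d-\log2\le v\le-\log d\qquad\text{on }U.
\end{equation}

Small translates of a closed disc in $U$ remain in $U$, so $v$ is upper semicontinuous. By Poletsky's theorem each $v_L$ is plurisubharmonic. On a fixed finite-dimensional section of $U$, the functions $v_L$ form a decreasing net with limit $v$. Integration against a Radon measure commutes with decreasing nets of upper semicontinuous functions on a compact set. Hence $v$ has the sub-mean value property, and so it is plurisubharmonic on $U$.

For $j\in\mathbb N$ consider the open set
$$\Omega_j=\big\{y\in U:\ \max\big(v(y)+\log(32\|\pi y\|),\ v(y)-j\big)<0\big\}.$$
It is defined by a plurisubharmonic function on $U$. By \eqref{sandwich}, on $\Omega_j$ we have $16\|\pi y\|<d(y)$ and $d(y)>e^{-j}/2$. Therefore the closure of $\Omega_j$ in $Y$ is contained in $U$. It follows that every finite-dimensional section of $\Omega_j$ is pseudoconvex near each of its boundary points, and hence is pseudoconvex. The increasing union $\widetilde\Omega=\bigcup\Omega_j$ is then pseudoconvex. As $\pi$ vanishes on $X$, we have $\widetilde\Omega\cap X=U\cap X=\Omega$.
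\end{proof}

The space $Z$ in the next proof is a version of a construction of Pe\l czy\'nski \cite{Pelczynski}; compare \cite{CK}, Proposition 3.3.

\begin{Prop}\label{FDD}
Suppose discs lift from $Y/X$, and that there are finite-rank operators $A_n:X\to Y$ with $A_nx\to x$ for all $x\in X$. Then there are a Banach space $Z$ with a finite-dimensional decomposition (FDD) and an isomorphic embedding $J:X\to Z$ such that every pseudoconvex domain in $X$ equals $J^{-1}(\Omega')$ for some pseudoconvex domain $\Omega'$ in $Z$.
\end{Prop}

\begin{proof}
Let $Z$ be the space of convergent sequences $(y_n)$ with $y_n\in A_1X+\cdots+A_nX$, under the supremum norm. The maps
$$(y_n)\mapsto(y_1,\ldots,y_k,y_k,y_k,\ldots)$$
are the partial sum projections of an FDD of $Z$. Put $Jx=(A_nx)$, and define $\Lambda:Z\to Y$ by $\Lambda((y_n))=\lim y_n$. Both operators are bounded and $\Lambda Jx=x$, so $J$ is an embedding. Given $\Omega$, take $\widetilde\Omega$ from Proposition \ref{extend}, and let $\Omega'$ be the component of $\Lambda^{-1}(\widetilde\Omega)$ which contains $J(\Omega)$.
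\end{proof}

\section{The main result}\label{mainsection}

The following lemma is the averaging argument of \cite{CK}, Lemma 4.3, applied to analytic discs. If an operator on $X$ vanishes on $M$, we use the same letter for the operator it induces on $X/M$.

\begin{Lem}\label{average}
Let $W$ have a shrinking basis with partial sum operators $S_k$, and let $X$ be a subspace of $W$ with (DL). For all $n\in\mathbb N$ and $\nu>0$ there are a convex combination $T$ of $\{S_k:k>n\}$ and a subspace $M\subset X\cap\ker T$, of finite codimension in $X$, with the following property. For every $f\in H^\infty(X/M)$ there is $g\in H^\infty(X)$ such that
$$\|Tf-g\|_{H^\infty(W)}\le\nu\|f\|_\infty.$$
\end{Lem}

\begin{proof}
Let $C$ be the constant in (DL), and let $(M_k,E_k)$ be a $C$-lifting pair for $X\cap\ker S_k$. On the weak$^*$ compact set $B_{W^*}$ define
$$\rho_k(w^*)=\sup\{|w^*(e-S_ke)|:\ e\in E_k,\ \|e\|\le1\}.$$
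These functions are continuous, since $E_k$ is finite-dimensional. Moreover $\rho_k(w^*)\le\|w^*-S_k^*w^*\|$, so they are uniformly bounded and tend to zero pointwise. Thus $(\rho_k)$ is weakly null in $C(B_{W^*})$. By Mazur's theorem there are $s>n$ and $\alpha_{n+1},\ldots,\alpha_s\ge0$, with sum one, such that
\begin{equation}\label{mazur}
\sum_{k=n+1}^s\alpha_k\rho_k(w^*)\le\nu/C,\qquad w^*\in B_{W^*}.
\end{equation}
Put $T=\sum_{k=n+1}^s\alpha_kS_k$ and $M=\bigcap_{k=n+1}^sM_k$.

Let $f\in H^\infty(X/M)$. Apply the $k$th lifting pair to the image of $f$ in $X/M_k$. This gives $g_k\in H^\infty(E_k)$ with $\|g_k\|_\infty\le C\|f\|_\infty$ and $S_kg_k=S_kf$. If $g=\sum\alpha_kg_k$, then
$$g-Tf=\sum_{k=n+1}^s\alpha_k(g_k-S_kg_k).$$
For $w^*\in B_{W^*}$ and $\zeta\in\D$ we therefore get from \eqref{mazur} that
$$|w^*(g(\zeta)-Tf(\zeta))|\le C\|f\|_\infty\sum_{k=n+1}^s\alpha_k\rho_k(w^*)\le\nu\|f\|_\infty,$$
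as required.
\end{proof}

We need two known results. For a subset $V$ of a domain $\Omega$, let $\widehat V$ be the set of $x\in\Omega$ such that $|\Phi(x)|\le\sup_V|\Phi|$ for all holomorphic functions $\Phi$ on $\Omega$.

\smallskip
\noindent(A) A domain in a separable Banach space is a domain of existence if and only if it is the union of an increasing sequence of open sets $V_j$ such that each $\widehat V_j$ is at positive distance from the complement of the domain (\cite{Mujica}, Theorem 11.4).

\smallskip
\noindent(B) Every pseudoconvex domain in a separable Banach space with (BAP) is a domain of existence (\cite{GK}, \cite{Noverraz}; see \cite{Mujica}, Section 45).

\begin{Thm}\label{main}
Let $X$ be a Banach space with separable dual and with (DL). For a domain $\Omega$ in $X$ the following are equivalent:
\newline (i) $\Omega$ is pseudoconvex.
\newline (ii) There are a Banach space $Z$ with an FDD, an isomorphic embedding $J:X\to Z$ and a pseudoconvex domain $\Omega'$ in $Z$ such that $\Omega=J^{-1}(\Omega')$.
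\newline (iii) $\Omega$ is a domain of existence.
\end{Thm}

\begin{proof}
The implication (iii) $\Rightarrow$ (i) holds in every Banach space (\cite{Mujica}, Section 37).

(i) $\Rightarrow$ (ii). By Zippin's theorem \cite{Zippin}, a space with separable dual embeds in a space with a shrinking basis. The complex case follows from the real one, because $X$ embeds in the complexification of its underlying real space. After renorming, we may assume that $X$ is a subspace of such a space $W$. Let $Q:W\to W/X$ be the quotient map.

For each $n\ge1$ let $T_n$ and $M_n$ be given by Lemma \ref{average} with $\nu=4^{-n}$. Then $T_nx\to x$ for $x\in X$. Applying the lemma to constant discs shows that $QT_n:X/M_n\to W/X$ has norm at most $4^{-n}$. Let $G$ be the $c_0$-sum of the spaces $X/M_n$, and form the pull-back
$$Y=\Big\{(w,z)\in W\oplus_\infty G:\ Qw=\sum_{n=1}^\infty2^nQT_nz_n\Big\}.$$
This is a closed subspace of $W\oplus_\infty G$. The contraction $\pi:Y\to G$, $\pi(w,z)=z$, has kernel $X\times\{0\}$, which we identify isometrically with $X$.

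Let $f=(f_n)\in H^\infty(G)$. Choose $g_n\in H^\infty(X)$ with $\|T_nf_n-g_n\|_\infty\le4^{-n}\|f\|_\infty$, and put
$$h=\Big(\sum_{n=1}^\infty2^n(T_nf_n-g_n),\ f\Big).$$
The series converges uniformly on $\D$, and $\|h\|_\infty\le\|f\|_\infty$. Since $Qg_n=0$, the holomorphic map $h$ takes its values in $Y$, and $\pi h=f$. The case of constant $f$ shows that $\pi$ identifies $Y/X$ isometrically with $G$. The general case then shows that discs lift from $Y/X$.

Next, for $x\in X$ let $q_nx\in G$ have $n$th coordinate $x+M_n$ and all other coordinates zero. The formula
$$A_nx=(T_nx,\ 2^{-n}q_nx)$$
defines a finite-rank operator $A_n:X\to Y$, and $A_nx\to(x,0)$. Proposition \ref{FDD} now gives (ii).

(ii) $\Rightarrow$ (iii). By (B) and (A), $\Omega'$ is an increasing union of open sets $V_j$ such that $\widehat V_j+\delta_jB_Z\subset\Omega'$ for some $\delta_j>0$. The open sets $J^{-1}(V_j)$ increase to $\Omega$. If $\Phi$ is holomorphic on $\Omega'$, then $\Phi\circ J$ is holomorphic on $\Omega$. Hence every $x$ in the hull of $J^{-1}(V_j)$ satisfies $Jx\in\widehat V_j$, and so $x+\delta_j\|J\|^{-1}B_X\subset\Omega$. Another application of (A) completes the proof.
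\end{proof}

\begin{Cor}\label{classes}
Suppose that $X$ is a separable UMD space, or that $X^*$ is separable and isomorphic to a subspace of $L_1[0,1]$. Then every pseudoconvex domain in $X$ is a domain of existence. In particular this holds in all subspaces and quotients of $L_p[0,1]$ and $S_p$, $1<p<\infty$, and in all quotients of $c_0$.
\end{Cor}

\begin{proof}
A separable UMD space is reflexive, so its dual is separable. Combine Theorem \ref{main} with Propositions \ref{UMD} and \ref{L1}.
\end{proof}

A polynomial on $X$ is {\it of finite type} if it is a polynomial in finitely many elements of $X^*$. Without the approximation property such polynomials need not approximate holomorphic functions on compact sets. In a UMD space they nevertheless determine hulls.

\begin{Cor}\label{hulls}
Let $X$ be a UMD space, not necessarily separable. For a nonempty compact set $K\subset X$ and $x_0\in X$ the following are equivalent:
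\newline (i) $|p(x_0)|\le\sup_K|p|$ for every polynomial $p$ of finite type.
\newline (ii) $u(x_0)\le\sup_Ku$ for every plurisubharmonic function $u$ on $X$.
\end{Cor}

\begin{proof}
Clearly (ii) implies (i). For the converse, the Hahn--Banach theorem allows us to replace $X$ by the closed span of $K\cup\{x_0\}$, so we assume that $X$ is separable. Suppose (i) holds and $u(x_0)>\sup_Ku$. Put $s_0=e^{-u(x_0)}$ and
$$\Omega=\{(x,t)\in X\oplus\C:\ \log|t|+u(x)<0\}.$$
This is a pseudoconvex domain in a separable UMD space. It contains $X\times\{0\}$, and it contains $K\times s\overline\D$ for some $s>s_0$. Take $J,Z,\Omega'$ and $(V_j)$ as in the proof of Theorem \ref{main}, and fix $j$ with $J(K\times s\overline\D)\subset V_j$.

Let $\Phi$ be holomorphic on $\Omega'$ with $|\Phi|\le1$ on $V_j$. Let $\Phi_k$ be its $k$th derivative in the direction $J(0,1)$, divided by $k!$. Cauchy's estimate gives $|\Phi_k(J(x,0))|\le s^{-k}$ for $x\in K$. On a compact convex subset of $\Omega'$, the function $\Phi_k$ is a uniform limit of polynomials of finite type: compose it with the projections of the FDD and apply the Oka--Weil theorem in finite dimensions. Using this on the closed convex hull of $J((K\cup\{x_0\})\times\{0\})$, we deduce from (i) that $|\Phi_k(J(x_0,0))|\le s^{-k}$. Summing the Taylor series,
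$$|\Phi(J(x_0,t))|\le(1-s_0/s)^{-1},\qquad |t|<s_0.$$
The same bound applies to every power of $\Phi$, so $J(x_0,t)\in\widehat V_j$ for $|t|<s_0$. This is impossible, since $J(x_0,s_0)\notin\Omega'$ and $\widehat V_j$ is at positive distance from $Z\setminus\Omega'$.
\end{proof}

\section{The uniform approximation property}\label{uap}

We do not know whether every space with separable dual has (DL). The last proposition relates this question to the approximation problem for $H^\infty$.

\begin{Prop}\label{conditional}
If $H^\infty$ has (UAP), then every Banach space with separable dual has (DL).
\end{Prop}

\begin{proof}
Let $\lambda$ be the constant in (UAP). Fix $N$, and choose $F$, $(E_j)$, $(F_j)$ and $(M_j)$ as in the proof of Proposition \ref{L1}. Let $r$ be the bound on the rank which corresponds to $\dim F$. Suppose that no $(M_j,E_j)$ is a $3\lambda$-lifting pair for $N$, and let $f_j\in H^\infty(X/M_j)$, of norm one, witness this.

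Regard $f_j$ as an operator of norm one from $F_j$ to $H^\infty$. Compose it with an operator on $H^\infty$, of norm at most $\lambda$ and rank at most $r$, which fixes the image of $F$. We obtain $f_j'\in H^\infty(X/M_j)$, with $\|f_j'\|_\infty\le\lambda$, which has the same image in $X/N$ as $f_j$. By Auerbach's lemma we can write
$$f_j'=\sum_{i=1}^r\varphi_{i,j}\,(x_{i,j}+M_j),\qquad\|\varphi_{i,j}\|_{H^\infty}\le1,\quad\|x_{i,j}\|\le2\lambda.$$
Let $\Sigma_j\subset\C^r$ be the closure of the range of $(\varphi_{1,j},\ldots,\varphi_{r,j})$. Pass to a subsequence such that $\Sigma_j\to\Sigma$ in the Hausdorff metric and $x_{i,j}\to x_i^{**}$ weak$^*$ for each $i$. Testing against $\bigcup F_j$ shows that $\|\sum_i\sigma_ix_i^{**}\|\le\lambda$ for $\sigma\in\Sigma$.

By local reflexivity there are $x_i\in X$, agreeing with $x_i^{**}$ on $F$, such that $\|\sum_i\sigma_ix_i\|\le2\lambda$ for $\sigma\in\Sigma$. Now $x_{i,j}+N\to x_i+N$ in norm, $E_1+N=X$, and $\bigcup E_j$ is dense. Hence there are $e_{i,j}\in E_j$ with $e_{i,j}-x_{i,j}\in N$ and $e_{i,j}\to x_i$. The disc $g_j=\sum_i\varphi_{i,j}e_{i,j}\in H^\infty(E_j)$ has the same image in $X/N$ as $f_j$, and $\limsup_j\|g_j\|_\infty\le2\lambda$. This contradicts the choice of $f_j$.
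\end{proof}

{\bf Remark.} By Theorem \ref{main} and Proposition \ref{conditional}, either the Levi problem has a positive solution in every space with separable dual, or $H^\infty$ fails (UAP). We make no claim about (UAP) for $H^\infty$, and Corollaries \ref{classes} and \ref{hulls} do not depend on it.

{\bf Remark.} Section \ref{extension} does not use separability of $X^*$. In the proof of Theorem \ref{main} that hypothesis serves only to supply the shrinking basis which makes $(\rho_k)$ weakly null in Lemma \ref{average}. For a separable space with nonseparable dual, our method would require a substitute for this step as well as a proof of (DL).

\end{document}
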